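\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,mathtools,hyperref}
\allowdisplaybreaks
\theoremstyle{plain}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{definition}[lemma]{Definition}
\theoremstyle{remark}
\newtheorem{remark}{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\D}{\mathbb D}
\newcommand{\Hs}{\mathsf H}
\newcommand{\Nc}{\mathcal N}
\newcommand{\Dc}{\mathcal D}
\newcommand{\ep}{\varepsilon}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}

\begin{document}

\title[Vanishing diffusion and the unstable Muskat problem]{Vanishing diffusion limit and selection of the sharp interface for the unstable Muskat problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study miscible flow in a porous medium, starting from a sharp interface between two fluids of different densities and viscosities. In the Rayleigh--Taylor and Saffman--Taylor unstable regimes, the problem without diffusion is ill-posed in Sobolev spaces and can have infinitely many weak solutions that mix the fluids. We determine which solution is selected by vanishing diffusion when the initial interface is a periodic analytic graph. On a time interval independent of the diffusivity $\kappa$, the diffusive solution is unique and converges to the classical Muskat solution, at the sharp rate $(\kappa t)^{1/(2q)}$ in $L^q$. In particular, no mixing zone opens. The result holds in every dimension, with no restriction on the slope, the viscosity ratio, or the sign of the Rayleigh--Taylor function. The proof uses the half derivative gained from a decreasing radius of analyticity, together with an estimate for Darcy's law across a thin layer that loses no derivative.
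\end{abstract}

\maketitle

MSC Subject Classifications: 35Q35, 35B25, 35R35, 76S05, 76E17\\

Keywords: Muskat problem; miscible displacement; vanishing diffusion; selection principle; analytic function space

\section{Introduction}
This paper concerns the equations of miscible displacement in a porous medium,
\begin{subequations}\label{system}
\begin{align}
&\partial_t c+u\cdot\nabla c=\kappa\Delta c,\label{system-1}\\
&\mu(c)u+\nabla P+\rho(c)e_d=0,\label{system-2}\\
&\nabla\cdot u=0.\label{system-3}
\end{align}
\end{subequations}
The unknowns are the concentration $c\in[0,1]$ of one of two fluids, the velocity $u=(v,u_d)$, and the pressure $P$. The constant $\kappa>0$ is the diffusivity. The viscosity $\mu$ and the density $\rho$ are given real analytic functions near $[0,1]$, and $\mu>0$. We work on $\D=\T^{d-1}\times\R$, where $d\ge2$ and $\T=\R/2\pi\mathbb Z$, with coordinates $(x,y)$. The pressure is periodic in $x$, and $u-Ve_d\in L^2(\D)$ for a given injection speed $V\in\R$. Initially the fluids are separated:
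\begin{equation}\label{data}
c|_{t=0}=c_0:=\mathbf 1_{\{y>h_0(x)\}}.
\end{equation}

When $\kappa=0$, solutions of the form $c=\mathbf 1_{\{y>h(t,x)\}}$ are governed by the Muskat problem
\begin{equation}\label{muskat}
\partial_th=\Nc(h):=(u_d-v\cdot\nabla_xh)|_{y=h},\qquad h(0)=h_0,
\end{equation}
where $u$ solves \eqref{system-2}--\eqref{system-3} with this $c$. Put $\sigma=\rho+V\mu$. A small perturbation of a flat interface with wave number $k$ grows at the rate $|k|(\sigma(1)-\sigma(0))/(\mu(1)+\mu(0))$. Hence \eqref{muskat} is ill-posed in Sobolev spaces if $\sigma(1)>\sigma(0)$, for instance if the heavy fluid lies on top. In this regime the equations without diffusion also have weak solutions in which the fluids mix at once, in a zone of width proportional to $t$ \cite{Sz,CCF}. The selection problem asks which solution is the physical one. We answer it for the limit $\kappa\to0$ and analytic interfaces. A flat interface simply diffuses, so the question is about curved ones, which excite the instability.

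Our starting point is the approach of Hu and Lin \cite{HL} to the stochastic primitive equations without horizontal viscosity. There, a decreasing radius of analyticity acts as a weak dissipation worth half a derivative, and vertical viscosity removes the need for vertical analyticity of the data. In a frame attached to a suitable moving graph, \eqref{system-1} has the same structure: the vertical velocity is the vertical primitive of $-\nabla_x\cdot v$, and the diffusion is strong only in the vertical direction. The following issues have to be resolved in order to use this.
\begin{enumerate}
\item The transition layer has thickness $\ep=\sqrt{\kappa t}$, and a direct energy estimate loses a factor $e^{C\sqrt{t/\kappa}}$. The graph therefore has to follow the layer very closely. We let it move with the diffusive flow, by \eqref{graph} below, and compare it with the Muskat interface only at the end.
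\item The weak dissipation leaves no room for a loss of regularity in Darcy's law. However, the viscosity varies by order one across the layer, and the trace theorem applied to the usual elliptic estimate loses half a derivative. Lemma~\ref{lemma:darcy} avoids this loss by localizing each horizontal frequency $k$ to its own vertical scale $1/|k|$.
\item In the stretched variable $z$, the vertical transport contains $z\partial_z$ multiplied by a horizontal derivative of $v$. We use a Gaussian weight, and carry $z\partial_z$ in the energy with one horizontal derivative fewer.
\item The layer starts with zero thickness, which produces coefficients of size $1/t$ that are not small. They are controlled because the resulting growth of the energy, at most $t^{3/4}$, is slower than the rate $t$ at which the errors vanish.
\end{enumerate}

\noindent{\bf Main results}. Let
\[
\Phi(z)=\frac1{\sqrt{4\pi}}\int_{-\infty}^ze^{-s^2/4}\,ds,\qquad m_0=(1+|\nabla_xh_0|^2)^{1/2}.
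\]
Solutions are understood in the sense of Definition~\ref{def:solution}.

\begin{theorem}[Selection of the sharp interface]\label{theorem:selection}
Let $h_0:\T^{d-1}\to\R$ be real analytic. There exist $T,C,a>0$, depending only on $d,\mu,\rho,V$ and $h_0$, with the following properties.
\begin{enumerate}
\item Problem \eqref{muskat} has a unique analytic solution $h$ on $[0,T]$.
\item For every $\kappa\in(0,1]$, problem \eqref{system}--\eqref{data} has a unique weak solution $(c^\kappa,u^\kappa)$ on $[0,T]$. For $0<t\le T$ and $\xi=(y-h(t,x))/\sqrt{\kappa t}$,
\begin{gather}
\|u^\kappa(t)\|_{L^\infty}+\sqrt{\kappa t}\,\|\nabla c^\kappa(t)\|_{L^\infty}\le C,\label{main-bound}\\
\big|c^\kappa(t,x,y)-\Phi(\xi/m_0(x))\big|\le C\sqrt t\,e^{-a\xi^2/2}.\label{main-profile}
\end{gather}
\item Let $c=\mathbf 1_{\{y>h\}}$, and let $u$ be its velocity. For $1\le q<\infty$ and $0<t\le T$,
\[
C^{-1}(\kappa t)^{\frac1{2q}}\le\|c^\kappa(t)-c(t)\|_{L^q}\le C(\kappa t)^{\frac1{2q}},\qquad \|u^\kappa(t)-u(t)\|_{L^2}\le C(\kappa t)^{\frac14}.
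\]
\end{enumerate}
\end{theorem}

The same limit is reached from perturbed data, which need not be analytic, if the perturbation is exponentially small.

\begin{theorem}[Perturbed data]\label{theorem:perturbed}
In the setting of Theorem~\ref{theorem:selection}, every weak solution $\tilde c$ of \eqref{system} on $[0,T]$ satisfies
\[
\|\tilde c(t)-c(t)\|_{L^2}\le C(\kappa t)^{\frac14}+e^{C\sqrt{t/\kappa}}\,\|\tilde c(0)-c_0\|_{L^2}.
\]
\end{theorem}

The exponent $\sqrt{t/\kappa}$ is attained by the linearized equations; see Remark~\ref{remark:sharp}.

\begin{remark}
In the model unstable case, analyticity is necessary for a classical solution to exist at all. Let $d=2$, let $\mu$ be constant, and let $\rho(1)>\rho(0)$. Reversing time turns \eqref{muskat} into the stable Muskat problem, whose solutions with data in $H^s(\T)$, $s>\frac32$, are analytic for positive times \cite{MM}. So Theorem~\ref{theorem:selection} covers every initial graph from which such a solution starts. This remark is not used in the proofs.
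\end{remark}

\noindent{\bf Related literature}. The instability of a displacement front was analyzed by Saffman and Taylor \cite{ST}. The Muskat problem is locally well-posed in Sobolev spaces under the Rayleigh--Taylor sign condition \cite{CG,CCG}, and ill-posed when the sign is reversed \cite{SCH,CG}. For equal viscosities, analytic solutions without a sign condition were used in \cite{CCFGL} to show that interfaces can overturn.

For the unstable regime, Otto \cite{Otto} proposed a relaxed model with a mixing zone. Its entropy solutions for analytic interfaces were constructed by Castro, Faraco and Gebhard \cite{CFG}. Convex integration gives infinitely many mixing solutions for flat \cite{Sz} and curved \cite{CCF,FS} interfaces; see \cite{Men,LM} for different viscosities. Selection criteria based on relaxation or on dissipation are discussed in \cite{Otto,Sz,CFG}. For the data \eqref{data} with $h_0$ analytic, Theorem~\ref{theorem:selection} shows that no solution with an immediately opening mixing zone is the vanishing diffusion limit. For $\kappa>0$, weak solutions of miscible displacement models are studied in \cite{Feng}, and Menon and Otto \cite{MO} proved upper bounds on the growth of the mixing zone. These works do not identify the limit $\kappa\to0$. To our knowledge, convergence to a curved unstable interface was not previously known, even for $d=2$, constant viscosity and small slope.

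The closest results of this type concern thin layers without diffusion: vortex layers for the Euler equations \cite{BP,CLS,EFM2,EFM3}, and almost sharp fronts for the surface quasi-geostrophic equation \cite{FR}. That only tangential analyticity matters in a thin layer is emphasized in \cite{EFM2}. The analytic energy method goes back to \cite{FT,LO}. We also borrow self-similar variables with Gaussian weights from the theory of viscous vortices \cite{Gal}, conormal derivatives from \cite{MR}, and the use of the tangential gradient and the normal flux as unknowns from \cite{AAM}.

Section~\ref{section:preliminary} fixes the coordinates and the norms. Section~\ref{section:diffusive} contains the estimates that are uniform in $\kappa$. In Section~\ref{section:limit} we pass to the limit and prove both theorems. Section~\ref{section:conclusion} lists what remains open, and the appendix proves the product and commutator estimates.

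\section{Preliminaries}\label{section:preliminary}

Constants $C$ depend only on $d,\mu,\rho,V$ and $h_0$, unless stated otherwise. We write $\Hs=\mathbf 1_{(0,\infty)}$.

\subsection{Notion of solution}
Let $c:\D\to[0,1]$ be measurable with $c-\Hs(y)\in L^2$. By the Lax--Milgram theorem, there is a unique field $u=u[c]$ such that $u-Ve_d\in L^2$ is divergence-free and
\[
\int_\D\mu(c)(u-Ve_d)\cdot\varphi=-\int_\D\big(\sigma(c)-\sigma(\Hs(y))\big)\varphi_d
\]
for all divergence-free $\varphi\in L^2$. Since $\sigma(\Hs(y))e_d$ is a gradient, this is the solution of \eqref{system-2}--\eqref{system-3}. Subtracting two such identities and taking $\varphi=u[\tilde c]-u[c]$ gives
\begin{equation}\label{darcy-L2}
\|u[\tilde c]-u[c]\|_{L^2}\le C(1+\|u[c]\|_{L^\infty})\|\tilde c-c\|_{L^2}.
\end{equation}

\begin{definition}\label{def:solution}
A \emph{weak solution} of \eqref{system} on $[0,T]$ is a function $c$ with values in $[0,1]$ such that $c-\Hs(y)\in C([0,T];L^2)$, $\nabla c\in L^2((0,T)\times\D)$, and \eqref{system-1} holds in distributions with $u=u[c]$. An \emph{analytic solution} of \eqref{muskat} is a solution that is $C^1$ in time with values in the bounded holomorphic functions on some complex strip around $\T^{d-1}$.
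\end{definition}

\begin{lemma}\label{lemma:stability}
Let $c,\tilde c$ be weak solutions, and suppose that $\|u[c](t)\|_{L^\infty}+\sqrt{\kappa t}\|\nabla c(t)\|_{L^\infty}\le C_*$ for $0<t\le T$. Then $\phi=\tilde c-c$ satisfies, with $C$ depending also on $C_*$,
\[
\|\phi(t)\|_{L^2}^2+2\kappa\int_0^t\|\nabla\phi\|_{L^2}^2\,ds\le e^{C\sqrt{t/\kappa}}\|\phi(0)\|_{L^2}^2.
\]
\end{lemma}
\begin{proof}
The function $\phi$ is bounded and belongs to $L^2_tH^1$. Also $\partial_t\phi=\kappa\Delta\phi-\nabla\cdot(\tilde u\phi+(\tilde u-u)c)$ belongs to $L^2_tH^{-1}$. We may therefore test with $\phi$. By incompressibility and \eqref{darcy-L2},
\[
\frac12\frac d{dt}\|\phi\|_{L^2}^2+\kappa\|\nabla\phi\|_{L^2}^2=-\int_\D\phi\,(\tilde u-u)\cdot\nabla c\le\frac C{\sqrt{\kappa t}}\|\phi\|_{L^2}^2 .
\]
The Gronwall inequality gives the result.
\end{proof}

\subsection{Flattened coordinates}
Given a smooth function $h(x)$, put $p=\nabla_xh$ and $\eta=y-h(x)$. We use the same letters for functions of $(x,y)$ and of $(x,\eta)$. In the coordinates $(x,\eta)$, define
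\[
U=(U',U_d)=(v,\,u_d-p\cdot v-V),\qquad G=(G',G_d)=\nabla_{x,\eta}\Pi,\qquad \Pi=-P.
\]
The chain rule gives $G_d=\mu u_d+\rho$ and $G'=\mu v+pG_d$. Hence \eqref{system-2}--\eqref{system-3} become
\begin{equation}\label{flat}
\nabla_x\cdot U'+\partial_\eta U_d=0,\quad\int_{\T^{d-1}}U_d\,dx=0,\quad G=\nabla_{x,\eta}\Pi,\quad G=A(c,p)U+f,
\end{equation}
where $\Pi$ is periodic in $x$, and
\begin{equation}\label{Af}
A(c,p)=\begin{pmatrix}A_{11}&A_{12}\\A_{21}&A_{22}\end{pmatrix}=\mu(c)\begin{pmatrix}I+p\otimes p&p\\p^{\mathsf T}&1\end{pmatrix},\qquad f=\sigma(c)\begin{pmatrix}p\\1\end{pmatrix}.
\end{equation}
The mean of $U_d$ vanishes because it is independent of $\eta$ and $U\in L^2$. The diffusion will involve the matrix
\[
B(p)=\begin{pmatrix}I&0\\-2p^{\mathsf T}&1+|p|^2\end{pmatrix},\qquad\zeta\cdot B(p)\zeta=|\zeta'-p\zeta_d|^2+\zeta_d^2 .
\]
Let $p_0=\nabla_xh_0$ and $m_*=\max m_0$. Fix $\gamma\in(0,1]$ such that the matrices $A(c,p_0(x))$, $c\in[0,1]$, and $B(p_0(x))$ have norms at most $1/\gamma$ and quadratic forms at least $\gamma|\zeta|^2$. Then $\gamma\le m_*^{-2}$. Set
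\[
\beta=\gamma^2/16,\qquad a=\gamma^3/64,\qquad c^0(x,z)=\Phi(z/m_0(x)),\qquad\Omega^0=\partial_zc^0.
\]
A \emph{reference concentration} $c^b(x,\eta)$ is either $\Hs(\eta)$, or $c^0(x,\eta/\ep)$ for some $\ep>0$.

Choose a strip $|\operatorname{Im}x_j|\le\tau_*$ on which $h_0,p_0,m_0$ are bounded and holomorphic, with $\operatorname{Re}m_0^{-2}\ge1/(2m_*^2)$. On it, $\Omega^0$ and its $z$-derivatives are bounded by a polynomial in $z$ times $e^{-z^2/(8m_*^2)}$. Moreover $c^0(x,z)-c^0(\operatorname{Re}x,z)\to0$ as $\operatorname{Im}x\to0$, uniformly in $z$. We only use finitely many \emph{coefficient functions} $\Psi(c,p)$, all real analytic near $[0,1]\times\R^{d-1}$. After decreasing $\tau_*$, each of them is bounded and holomorphic within a fixed distance of all values taken by $(c^b,p_0)$ on the strip.

\subsection{Functional settings}
Put $r=d$, so that $r-1>(d-1)/2$. For parameters $R\ge1$, $0\le\tau\le\tau_0<\tau_*$ and $K\in[1,\infty]$, and for $k\in\mathbb Z^{d-1}$, let
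\[
\la k\ra=1+|k|/R,\qquad|k|_K=\min(|k|,K),\qquad M_s(k)=\la k\ra^se^{\tau|k|_K}.
\]
We identify symbols with Fourier multipliers in $x$, and write $\Lambda,\Lambda_K$ for the multipliers $|k|,|k|_K$. For functions of $x$, define
\[
|f|_s=\|M_sf\|_{L^2(\T^{d-1})}.
\]
This is an analytic norm when $K=\infty$ and $\tau>0$. When $K<\infty$ it is equivalent to the $H^s$ norm, which will justify our computations.

\subsubsection{Norms for the velocity}
For functions of $(x,\eta)$ and $\eta_0\in\R$, define
\[
W_{s,\eta_0}(k,\eta)=\frac{\la k\ra^{1/2}M_s(k)}{1+\beta\la k\ra|\eta-\eta_0|},\qquad[f]_s=\sup_{\eta_0}\|W_{s,\eta_0}f\|_{L^2(\D)},\qquad\tn f_s=[f]_s+\sup_\eta|f(\eta)|_s .
\]
Since $\int W_{s,\eta_0}^2\,d\eta=2M_s^2/\beta$, we have
\begin{equation}\label{embed}
\tn f_s^2\le C\sum_kM_s(k)^2\sup_\eta|\hat f(k,\eta)|^2 .
\end{equation}
Thus $\tn f_s\le C|f|_s$ if $f$ is independent of $\eta$. By the Minkowski inequality we also get
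\begin{equation}\label{primitive}
\tn{\textstyle\int_{-\infty}^\eta f}_s\le C\int_\R|f(\eta)|_s\,d\eta .
\end{equation}

\subsubsection{Norms for the layer}
For functions of $(x,z)$, define
\[
\|f\|_s^2=\int_\R|f(z)|_s^2\,e^{2az^2}\,dz,
\]
with inner product $(\cdot,\cdot)_s$. Clearly $\int|f|_s\,dz\le C\|f\|_s$. If $f$ and $\partial_zf$ decay like $e^{-a'z^2}$ for some $a'>a$, then by Lemma~\ref{lemma:hardy},
\begin{equation}\label{hardy}
\|(1+|z|)f\|_s+\sup_ze^{az^2}|f(z)|_s\le C\|\partial_zf\|_s .
\end{equation}

\subsubsection{Choice of the parameters}
By Lemma~\ref{lemma:commutator}, we can fix $R$ large and $\tau_0$ small so that the following holds. Let $\varphi$ be $B(p_0)$, or $A(c^b,p_0)$ at a fixed $\eta$. Let $m$ be $M_s$, or $W_{s,\eta_0}$ at a fixed $\eta$, where $r-1\le s\le r+\frac12$. Then
\begin{equation}\label{commutator}
\|m(\varphi f)-\varphi\,mf\|_{L^2(\T^{d-1})}\le\frac\gamma8\|mf\|_{L^2(\T^{d-1})} .
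\end{equation}
This is what allows arbitrary slopes. From now on $R$ and $\tau_0$ are fixed, and no constant depends on $\tau$, $K$, $\ep$ or $\kappa$. Products and compositions are estimated by Lemma~\ref{lemma:product}.

\section{The diffusive problem}\label{section:diffusive}

We first estimate the velocity in terms of the layer. We then introduce smooth approximate initial data, and bound the corresponding solutions on a time interval independent of $\kappa$.

\subsection{Estimates for Darcy's law}
Given $(c,p)$ and a reference concentration $c^b$, put $N_s=\tn{c-c^b}_s+|p-p_0|_s$.

\begin{lemma}\label{lemma:darcy}
There is $\vartheta>0$ such that the following holds whenever
\begin{equation}\label{small}
N_r\le\vartheta .
\end{equation}
Let $r-1\le s\le r+\frac12$. Let $(U,G)$ solve \eqref{flat} with an arbitrary source $f$, and assume that $\tn{(U,G)}_s<\infty$. Then
\[
\tn{(U,G)}_s\le C\big(\tn f_s+N_s\tn f_{r-1}\big).
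\]
\end{lemma}
\begin{proof}
Write $G=A^bU+f^b$, where $A^b=A(c^b,p_0)$ and $f^b=f+(A(c,p)-A^b)U$. Let $W=W_{s,\eta_0}$. Unlabeled norms in this proof are those of $L^2(\D)$.

For $k\ne0$, the equations \eqref{flat} give $\hat U\cdot\overline{\hat G}=\partial_\eta(\hat U_d\overline{\hat\Pi})$ and $|\hat\Pi|=|\hat G'|/|k|$. In addition, $|\partial_\eta W^2|\le2\beta\la k\ra W^2\le4\beta|k|W^2$. For $k=0$, both $\hat U_d$ and $\hat G'$ vanish, so $\hat U\cdot\overline{\hat G}=0$. We integrate by parts in $\eta$. There are no boundary terms, because $\hat U_d$ and $\hat\Pi$ are bounded for $k\neq 0$ and $W\to0$. The result is
\[
\Big|\int_\D WU\cdot WG\Big|\le4\beta\|WU\|\|WG\|.
\]
By \eqref{commutator}, $WG=A^bWU+\mathsf e$ with $\|\mathsf e\|\le\frac\gamma8\|WU\|+[f^b]_s$. The ellipticity of $A^b$ now yields
\[
\gamma\|WU\|\le\|\mathsf e\|+4\beta\big(\gamma^{-1}\|WU\|+\|\mathsf e\|\big)\le\tfrac\gamma4\|WU\|+2\|\mathsf e\|\le\tfrac\gamma2\|WU\|+2[f^b]_s .
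\]
Taking the supremum over $\eta_0$, we obtain $[U]_s+[G]_s\le C[f^b]_s$.

Next we bound the supremum in $\eta$. For a function $\phi$ of one variable,
\[
|\phi(\eta_0)|^2\le C\int_{|\eta-\eta_0|\le1/\la k\ra}\big(\la k\ra|\phi|^2+\la k\ra^{-1}|\partial_\eta\phi|^2\big)\,d\eta .
\]
We apply this to $\hat G'$ and $\hat U_d$, whose $\eta$-derivatives are $ik\hat G_d$ and $-ik\cdot\hat U'$. Multiplying by $M_s^2$ and summing over $k$ gives
\begin{equation}\label{trace}
\sup_\eta|(G',U_d)(\eta)|_s\le C([U]_s+[G]_s).
\end{equation}
The other components are given by $U'=(A^b_{11})^{-1}(G'-A^b_{12}U_d-(f^b)')$ and $G=A^bU+f^b$. Hence, by Lemma~\ref{lemma:product},
\[
\tn{(U,G)}_s\le C\tn{f^b}_s\le C\big(\tn f_s+\vartheta\tn U_s+N_s\tn U_{r-1}\big).
\]
For $s=r-1$, the last two terms are absorbed if $\vartheta$ is small. Inserting the resulting bound for $\tn U_{r-1}$ proves the general case.
\end{proof}

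For the physical source \eqref{Af}, Lemmas~\ref{lemma:darcy} and \ref{lemma:product} give
\begin{equation}\label{velocity}
\tn{(U,G)}_s\le C(1+N_s),\qquad r-1\le s\le r+\tfrac12 .
\end{equation}
Let us check the finiteness assumption, first for $K<\infty$. It is clear for the smooth solutions of Lemma~\ref{lemma:smooth} below. For $c=\Hs(\eta)$ and smooth $h$, the source $f$ differs from a gradient by a field that is smooth in $x$ and compactly supported in $\eta$. Difference quotients in $x$ then give $\partial_x^\alpha U\in L^2(\D)$ for every $\alpha$. So $[U]_s$ and $[G]_s$ are finite, and \eqref{trace}, together with $U'=A_{11}^{-1}(G'-A_{12}U_d-f')$, shows that $\tn{(U,G)}_s$ is finite. In both cases, \eqref{velocity} for $K=\infty$ follows by monotone convergence.

\subsection{Approximation scheme}
Let $\kappa\in(0,1]$ and $\delta\in(0,1)$. We solve \eqref{system} for $t\ge\delta$ with
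\begin{equation}\label{data-delta}
c(\delta,x,y)=c^0\big(x,(y-h_0(x))/\sqrt{\kappa\delta}\big).
\end{equation}

\begin{lemma}\label{lemma:smooth}
Problem \eqref{system}, \eqref{data-delta} has a smooth solution on a maximal interval $[\delta,T^*)$, with $0\le c\le1$ and with $\nabla c$ and $u-Ve_d$ in $C([\delta,T^*);H^n)$ for all $n$. If $T^*<\infty$, then $\|u\|_{L^\infty}+\|\nabla c\|_{L^\infty}$ is unbounded on $[\delta,T^*)$. On compact subintervals, every space-time derivative of $\nabla c$ is $O(e^{-2ay^2/(\kappa t)})$, with constants that may depend on $\kappa$ and $\delta$.
\end{lemma}
\begin{proof}
Extend $\mu$ and $\rho$ smoothly to $\R$, with $\mu$ bounded below by a positive constant. Let $\chi(y)$ be a smooth function equal to $\Hs(y)$ for $|y|\ge1$. Differentiating \eqref{system-2} and using the Moser commutator inequality, we find by induction on $n$ that
\[
\|u-Ve_d\|_{H^n}\le C_n(\|u\|_{L^\infty},\|\nabla c\|_{L^\infty})(1+\|c-\chi\|_{H^n}).
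\]
In the same way, $c-\chi\mapsto u-Ve_d$ is locally Lipschitz in $H^n$ for $n>\frac d2+1$. Thus \eqref{system-1} is a semilinear heat equation whose nonlinearity loses one derivative. Local existence follows by contraction, the continuation criterion from the $H^n$ energy estimate, and $0\le c\le1$ from the maximum principle.

For the decay, let $\psi=3a\min(|y|,L)^2/(\kappa t)$. Since $24a\le1$, we have $\partial_t\psi+2\kappa|\nabla\psi|^2\le0$. The field $\nabla c$ solves a linear parabolic system with smooth bounded coefficients. The energy estimate with weight $e^{2\psi}$ therefore bounds $\sum_{|\alpha|\le n}\|e^\psi\partial^\alpha\nabla c\|_{L^2}$ on compact time intervals, in terms of its initial value and uniformly in $L$. The initial value is bounded uniformly in $L$, because $3a<1/(4m_*^2)$. Let $L\to\infty$ and apply the Sobolev inequality. Time derivatives are recovered from the equation.
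\end{proof}

We attach to this solution the graph $h=h^{\kappa,\delta}$ defined by
\begin{equation}\label{graph}
\partial_th=\kappa\Delta_xh+u_d(t,x,h)-v(t,x,h)\cdot\nabla_xh,\qquad h(\delta)=h_0 .
\end{equation}
This parabolic equation has smooth bounded coefficients and is linear in $\nabla_xh$, so it has a smooth solution on all of $[\delta,T^*)$. We flatten with respect to $h$. Then $\partial_th=\kappa\Delta_xh+V+U_d|_{\eta=0}$, and $g=p-p_0$ satisfies
\begin{equation}\label{g-equation}
\partial_tg=\kappa\Delta_xg+\kappa\Delta_xp_0+\nabla_xU_d|_{\eta=0}.
\end{equation}
By \eqref{flat}, the vertical velocity relative to the new coordinates is
\[
V+U_d-\partial_th=-\int_0^\eta\nabla_x\cdot v\,d\tilde\eta-\kappa\Delta_xh .
\]
The Laplacian becomes $\Delta_x-2p\cdot\nabla_x\partial_\eta+(1+|p|^2)\partial_\eta^2-(\Delta_xh)\partial_\eta$. The two terms containing $\Delta_xh$ cancel, and \eqref{system-1} turns into
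\begin{equation}\label{hydrostatic}
\partial_tc+v\cdot\nabla_xc-b\,\eta\partial_\eta c=\kappa\big(\Delta_x-2p\cdot\nabla_x\partial_\eta+(1+|p|^2)\partial_\eta^2\big)c,
\end{equation}
where $b(x,\eta)=\int_0^1(\nabla_x\cdot v)(x,\theta\eta)\,d\theta$. This is the hydrostatic structure mentioned in the introduction.

Now let $\ep=\sqrt{\kappa t}$, $z=\eta/\ep$ and $\Omega=\partial_zc$. Write $\nabla_\ep=(\ep\nabla_x,\partial_z)$ and
\[
L_pf=\tfrac12\partial_z(zf)+\nabla_\ep\cdot\big(B(p)\nabla_\ep f\big).
\]
We rewrite \eqref{hydrostatic} in the variables $(t,x,z)$ and differentiate in $z$. Using $\partial_z(zb)=\nabla_x\cdot v$, we get
\[
t\partial_t\Omega=L_p\Omega+tF,\qquad F=-v\cdot\nabla_x\Omega+b\,z\partial_z\Omega+(\nabla_x\cdot v)\Omega-\partial_zv\cdot\nabla_xc .
\]
By \eqref{flat}, $v=(I+p\otimes p)^{-1}[(G'-\sigma(c)p)/\mu(c)-pU_d]$. Since $\partial_\eta G'=\nabla_xG_d$ and $\partial_\eta U_d=-\nabla_x\cdot v$, it follows that $\partial_zv=\Omega q_0+\ep q_1$, with
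\[
q_0=(I+p\otimes p)^{-1}\Big[\frac d{dc}\Big(\frac1\mu\Big)G'-\frac d{dc}\Big(\frac\sigma\mu\Big)p\Big],\qquad q_1=(I+p\otimes p)^{-1}\Big[\frac{\nabla_xG_d}{\mu(c)}+p\,\nabla_x\cdot v\Big].
\]
Therefore
\begin{equation}\label{F}
F=-v\cdot\nabla_x\Omega+b\,z\partial_z\Omega+(\nabla_x\cdot v-q_0\cdot\nabla_xc)\Omega-\ep q_1\cdot\nabla_xc .
\end{equation}
Finally, $\frac12\partial_z(z\Omega^0)+m_0^2\partial_z^2\Omega^0=0$. So the remainder $\Theta=\Omega-\Omega^0$ solves
\begin{equation}\label{Theta}
t\partial_t\Theta=L_p\Theta+S+tF,\qquad\Theta(\delta)=0,
\end{equation}
with
\[
S=(|p|^2-|p_0|^2)\partial_z^2\Omega^0+\ep^2\Delta_x\Omega^0-2\ep p\cdot\nabla_x\partial_z\Omega^0 .
\]

\subsection{Energy estimates}
Put $\Dc_s(f)=\|\nabla_\ep f\|_s$, and let $Z=(\partial_z,z\partial_z)$. By Lemma~\ref{lemma:smooth}, when $K<\infty$ all norms below are finite and continuous in time, and all integrations by parts are justified.

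\begin{lemma}\label{lemma:linear}
If $\vartheta$ is small enough and $|g|_r\le\vartheta$, then for $s\in\{r-1,r\}$,
\[
(L_pf,f)_s\le\tfrac14\|f\|_s^2-\tfrac\gamma4\Dc_s(f)^2 .
\]
\end{lemma}
\begin{proof}
Integration by parts gives $(\frac12\partial_z(zf),f)_s=\frac14\|f\|_s^2-a\|zf\|_s^2$. By \eqref{commutator} and Lemma~\ref{lemma:product}, $M_s(B(p)\nabla_\ep f)$ differs from $B(p_0)M_s\nabla_\ep f$ by at most $(\frac\gamma8+C\vartheta)\Dc_s(f)\le\frac\gamma2\Dc_s(f)$ in the weighted $L^2$ norm. Hence
\begin{align*}
\big(\nabla_\ep\cdot(B(p)\nabla_\ep f),f\big)_s&=-\big(B(p)\nabla_\ep f,\nabla_\ep f+4azfe_d\big)_s\\
&\le-\frac\gamma2\Dc_s(f)^2+\frac{8a}\gamma\Dc_s(f)\|zf\|_s\le-\frac\gamma4\Dc_s(f)^2+\frac{64a^2}{\gamma^3}\|zf\|_s^2 .
\end{align*}
The last coefficient equals $a$, and the lemma follows.
\end{proof}

\begin{proposition}\label{prop:energy}
There exist $T\in(0,1]$ and $C$ such that $T^*>T$ for all $\kappa\in(0,1]$ and $\delta\in(0,T)$. For $t\in[\delta,T]$, with $\tau=\tau_0/2$ and $K=\infty$, condition \eqref{small} holds with $c^b=c^0(x,\eta/\ep)$, and
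\begin{equation}\label{uniform}
\|\Theta\|_r+\|Z\Theta\|_{r-1}+|g|_r\le C\sqrt t,\qquad\tn U_r\le C .
\end{equation}
In the original variables, $\|u\|_{L^\infty}+\ep\|\nabla c\|_{L^\infty}\le C$.
\end{proposition}
\begin{proof}
Let $\tau(t)=\tau_0-\lambda t$, where $\lambda$ is chosen below, and let $T\le\min(1,\tau_0/(2\lambda))$. Fix a finite $K\ge\max(1,8\lambda/(\gamma\kappa))$. With constants $0<\alpha_1\le1\le\alpha_2$ to be chosen, define
\[
E_0=\|\Theta\|_r^2+\alpha_1\|Z\Theta\|_{r-1}^2,\qquad E=E_0+\alpha_2|g|_r^2 .
\]
Then $E(\delta)=0$. Since $c-c^0=\int_{-\infty}^z\Theta$, \eqref{primitive} gives $N_s\le C\|\Theta\|_s+|g|_s$. So there is $\vartheta_1\in(0,1]$, independent of $\alpha_1$ and $\alpha_2$, such that $E\le\vartheta_1^2$ implies \eqref{small}. We work on the largest subinterval of $[\delta,T]\cap[\delta,T^*)$ starting at $\delta$ on which $E\le\vartheta_1^2$. In this proof, $C$ may depend on $\alpha_1,\alpha_2$, while $C_0$ does not. Neither depends on $\lambda$. Set
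\[
Y=1+\|\Theta\|_{r+\frac12}+\|Z\Theta\|_{r-\frac12}+|g|_{r+\frac12},\qquad\Dc=\Dc_r(\Theta),\qquad\Dc'=\Dc_{r-1}(Z\Theta).
\]

\noindent\textbf{Estimates of the nonlinear terms:}
We have $\|\Omega\|_r+\|Z\Omega\|_{r-1}\le C$ and $\|\Omega\|_{r+1/2}+\|Z\Omega\|_{r-1/2}\le CY$. By \eqref{velocity},
\begin{equation}\label{U-top}
\tn{(U,G)}_r\le C,\qquad\tn{(U,G)}_{r+\frac12}\le CY .
\end{equation}
The function $\nabla_xc$ vanishes as $z\to\pm\infty$, and $\partial_z\nabla_xc=\nabla_x\Omega$. Thus \eqref{hardy} gives
\[
\|(1+|z|)\nabla_xc\|_{s-1}+\sup_z|\nabla_xc|_{s-1}\le C\|\Omega\|_s .
\]
It follows that $\sup_z|q_0|_r\le C$, and that each of the four multipliers $\phi=v$, $b$, $\nabla_x\cdot v-q_0\cdot\nabla_xc$, $\ep q_1$ in \eqref{F} satisfies
\[
\sup_z|\phi|_{r-1}\le C,\qquad\sup_z|\phi|_{r-\frac12}\le CY .
\]
Each of the four remaining factors $\psi=\nabla_x\Omega$, $z\partial_z\Omega$, $\Omega$, $\nabla_xc$ satisfies
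\[
\|\psi\|_{r-1}\le C,\qquad\|\psi\|_{r-\frac12}\le CY,\qquad\|(1+|z|)\psi\|_{r-1}\le C(1+\Dc+\Dc').
\]
For the last bound we applied \eqref{hardy} to $\Theta$ and to $Z\Theta$. The product estimate \eqref{tame} now yields
\begin{equation}\label{F-bounds}
\|F\|_{r-\frac12}\le CY,\qquad\|(1+|z|)F\|_{r-1}\le C(1+\Dc+\Dc').
\end{equation}
The explicit form of $S$ gives $\|S\|_r+\|ZS\|_{r-1}\le C_0(|g|_r+\ep)$.

\noindent\textbf{Differential inequalities:}
Take the inner product of \eqref{Theta} with $\Theta$. Since $|(F,\Theta)_r|\le\|F\|_{r-1/2}\|\Theta\|_{r+1/2}$, Lemma~\ref{lemma:linear} and \eqref{F-bounds} give
\begin{equation}\label{est-1}
\frac t2\frac d{dt}\|\Theta\|_r^2+\lambda t\|\Lambda_K^{\frac12}\Theta\|_r^2+\frac\gamma4\Dc^2\le\frac14\|\Theta\|_r^2+C_0(|g|_r+\ep)\|\Theta\|_r+CtY^2 .
\end{equation}
Next apply $Z$ to \eqref{Theta}. The commutators are
\[
[\partial_z,L_p]\Theta=\tfrac12\partial_z\Theta,\qquad[z\partial_z,L_p]\Theta=2\partial_z\big(\ep p\cdot\nabla_x\Theta-(1+|p|^2)\partial_z\Theta\big).
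\]
One integration by parts in $z$ and \eqref{hardy} show that
\[
|([Z,L_p]\Theta,Z\Theta)_{r-1}|\le C_0\Dc\Dc',\qquad|(ZF,Z\Theta)_{r-1}|\le C\|(1+|z|)F\|_{r-1}\Dc' .
\]
Consequently,
\begin{multline}\label{est-2}
\frac t2\frac d{dt}\|Z\Theta\|_{r-1}^2+\lambda t\|\Lambda_K^{\frac12}Z\Theta\|_{r-1}^2+\frac\gamma4\Dc'^2\\
\le\frac14\|Z\Theta\|_{r-1}^2+C_0(|g|_r+\ep)\|Z\Theta\|_{r-1}+C_0\Dc\Dc'+Ct(1+\Dc+\Dc')\Dc' .
\end{multline}
From \eqref{g-equation} and \eqref{U-top}, splitting the horizontal derivative evenly as in \eqref{est-1}, we get
\begin{equation}\label{est-3}
\frac t2\frac d{dt}|g|_r^2+\lambda t|\Lambda_K^{\frac12}g|_r^2+\ep^2|\nabla_xg|_r^2\le CtY^2 .
\end{equation}\noindent\textbf{Choice of the constants:}
Add \eqref{est-1}, $\alpha_1$ times \eqref{est-2}, and $\alpha_2$ times \eqref{est-3}. Choose $\alpha_1$ so small that $C_0\alpha_1\Dc\Dc'\le\frac\gamma{16}(\Dc^2+\alpha_1\Dc'^2)$. Then choose $\alpha_2=\max(1,48C_0^2)$, so that
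\[
\tfrac14E_0+2C_0(|g|_r+\ep)E_0^{1/2}\le\tfrac38E_0+16C_0^2(|g|_r^2+\ep^2)\le\tfrac38E+Ct .
\]
For small $T$, the last term of \eqref{est-2} contributes at most $Ct+\frac\gamma{16}(\Dc^2+\alpha_1\Dc'^2)$. At least $\frac\gamma8(\Dc^2+\alpha_1\Dc'^2)$ remains on the left. By the choice of $K$,
\[
\lambda t|k|_K+\tfrac\gamma8\ep^2|k|^2\ge\lambda t|k|\qquad\text{for all }k .
\]
Set $\mathcal Y=\|\Lambda^{\frac12}\Theta\|_r^2+\alpha_1\|\Lambda^{\frac12}Z\Theta\|_{r-1}^2+\alpha_2|\Lambda^{\frac12}g|_r^2$. Then $Y^2\le C(1+\mathcal Y)$, and we arrive at
\[
\frac t2\frac{dE}{dt}+\lambda t\mathcal Y\le\frac38E+C_1t(1+\mathcal Y),
\]
with $C_1$ independent of $\lambda,\kappa,\delta$ and $K$. Take $\lambda=C_1$. Then $(t^{-3/4}E)'\le2C_1t^{-3/4}$, and so $E\le8C_1t$. If $8C_1T<\vartheta_1^2$, this bound extends by continuity to all of $[\delta,T]\cap[\delta,T^*)$.

Since $\tau(t)\ge\tau_0/2$, letting $K\to\infty$ gives \eqref{small} and \eqref{uniform}. By \eqref{hardy}, $|\Omega|\le C\|\partial_z\Omega\|_{r-1}\le C$. The functions $\nabla_xc$, $p$ and $U$ are bounded as well. Hence $\|u\|_{L^\infty}+\ep\|\nabla c\|_{L^\infty}\le C$ in the original variables, and Lemma~\ref{lemma:smooth} gives $T^*>T$.
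\end{proof}

\section{The vanishing diffusion limit}\label{section:limit}

In this section $K=\infty$. For $\tau\le\tau_0/4$, a norm of any fixed index is controlled by the corresponding norm of index $r$ and radius $\tau_0/2$. Let $\mathcal B$ be the set of $h$ such that $|\nabla_xh-p_0|_r\le\vartheta$ at radius $\tau_0/2$. For $h\in\mathcal B$, let $(U^\sharp,G^\sharp)$ be the Darcy solution \eqref{flat}--\eqref{Af} with $c=\Hs(\eta)$. Then
\[
\Nc(h)=V+U^\sharp_d|_{\eta=0},
\]
and $\tn{(U^\sharp,G^\sharp)}_r\le C$ at radius $\tau_0/2$, by \eqref{velocity}.

\subsection{Convergence of the interfaces}

\begin{lemma}\label{lemma:consistency}
Let $\tau\le\tau_0/4$.
\begin{enumerate}
\item For $h^1,h^2\in\mathcal B$, we have $|\Nc(h^1)-\Nc(h^2)|_{r-\frac12}\le C|h^1-h^2|_{r+\frac12}$.
\item For $t\in[\delta,T]$, we have $h^{\kappa,\delta}(t)\in\mathcal B$ and $|\partial_th^{\kappa,\delta}-\Nc(h^{\kappa,\delta})|_r\le C(\ep+\kappa)$.
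\end{enumerate}
\end{lemma}
\begin{proof}
For (1), let $p^i=\nabla_xh^i$. The difference of the two solutions, each in its own flattened coordinates, solves \eqref{flat} with matrix $A(\Hs,p^1)$ and source
\[
\big(A(\Hs,p^1)-A(\Hs,p^2)\big)U^{\sharp,2}+\sigma(\Hs)(p^1-p^2,0).
\]
The $\tn\cdot_{r-1/2}$ norm of this source is at most $C|p^1-p^2|_{r-1/2}$. Lemma~\ref{lemma:darcy} gives the claim.

For (2), Proposition~\ref{prop:energy} shows that $h=h^{\kappa,\delta}(t)\in\mathcal B$ and $|\kappa\Delta_xh|_r\le C\kappa$. It remains to bound $U_d-U_d^\sharp$ by $C\ep$. Let $A^\sharp$ and $f^\sharp$ be given by \eqref{Af} with $c=\Hs(\eta)$ and $p=\nabla_xh$. Then
\[
G=A^\sharp U+f^\sharp+\mathcal R,\qquad\mathcal R=(A(c,p)-A^\sharp)U+(\sigma(c)-\sigma(\Hs))(p,1).
\]
At radius $\tau_0/2$, we have $|c-\Hs|_r\le C\|\Omega\|_re^{-az^2}$ by the Cauchy--Schwarz inequality. For large $|z|$, we expand $\mu$ and $\sigma$ in power series at $0$ or $1$. For bounded $z$, we use that $|\mu(c)|_r+|\sigma(c)|_r\le C$. Together these give $|\mathcal R(\eta)|_r\le Ce^{-a\eta^2/\ep^2}$ at radius $\tau_0/2$.

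We remove $\mathcal R$ by a corrector. Define
\[
\phi_1=-(A_{11}^\sharp)^{-1}\mathcal R',\qquad\phi_2=\mathcal R_d+A^\sharp_{21}\phi_1,\qquad I_j=\int_{-\infty}^\eta\phi_j\,d\tilde\eta ,
\]
so that $\mathcal R=(0,\phi_2)-A^\sharp(\phi_1,0)$. By \eqref{primitive}, $\tn{\nabla_xI_j}_r\le C\ep$ at radius $\tau\le\tau_0/4$. Let
\[
\tilde U=U-U^\sharp-(\phi_1,-\nabla_x\cdot I_1),\qquad\tilde G=G-G^\sharp-(\nabla_xI_2,\phi_2).
\]
These fields have finite $\tn\cdot_r$ norms. The field $\tilde U$ is divergence-free, $\tilde U_d$ has zero mean in $x$, and $\tilde G$ is a gradient. Moreover,
\[
\tilde G=A^\sharp\tilde U-A^\sharp(0,\nabla_x\cdot I_1)-(\nabla_xI_2,0).
\]
Lemma~\ref{lemma:darcy} yields $\tn{\tilde U}_r\le C\ep$. Since $U_d-U_d^\sharp=\tilde U_d-\nabla_x\cdot I_1$, the proof is complete.
\end{proof}

\begin{proposition}\label{prop:interface}
After decreasing $T$, problem \eqref{muskat} has a unique analytic solution $h$ on $[0,T]$, and
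\begin{equation}\label{interface-rate}
\|h^{\kappa,\delta}(t)-h(t)\|_{L^\infty}\le C\big(\ep\sqrt t+\delta\big),\qquad\delta\le t\le T .
\end{equation}
\end{proposition}
\begin{proof}
Suppose that $h^1(t),h^2(t)\in\mathcal B$ satisfy $\partial_th^i=\Nc(h^i)+e^i$, with the same initial value. Let $\phi=h^1-h^2$ and $\tau(t)=\tau_0/4-\lambda't$. By Lemma~\ref{lemma:consistency}(1),
\[
\frac12\frac d{dt}|\phi|_r^2+\lambda'|\Lambda^{\frac12}\phi|_r^2\le C_2\big(|\phi|_r^2+|\Lambda^{\frac12}\phi|_r^2\big)+|e^1-e^2|_r|\phi|_r .
\]
Take $\lambda'=C_2$ and $T\le\tau_0/(8\lambda')$. Then
\begin{equation}\label{muskat-stability}
|\phi(t)|_r\le C\int_0^t\big(|e^1|_r+|e^2|_r\big)\,ds .
\end{equation}

Extend $h^{\kappa,\delta}$ by $h_0$ on $[0,\delta]$. Its error $e$ is bounded on $[0,\delta]$, and is controlled by Lemma~\ref{lemma:consistency}(2) afterwards. Since $\kappa\le1$,
\[
\int_0^t|e|_r\,ds\le C(t\ep+\kappa t+\delta)\le C(\ep\sqrt t+\delta).
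\]
By \eqref{muskat-stability}, $h^{\kappa,\delta}$ is a Cauchy family as $(\kappa,\delta)\to(0,0)$, uniformly on $[0,T]$ at radius $\tau_0/8$. Its limit $h$ takes values in $\mathcal B$ by Fatou's lemma. Lemma~\ref{lemma:consistency} allows us to pass to the limit in the time-integrated equation, so $h$ is an analytic solution of \eqref{muskat}. Applying \eqref{muskat-stability} to $h^{\kappa,\delta}$ and $h$ gives \eqref{interface-rate}.

For uniqueness, let two analytic solutions agree up to a time $t_0<T$. Use their common value at $t_0$ in place of $h_0$, and take $\tau_0$ smaller than the widths of both strips. For a short time, both solutions stay in the corresponding set $\mathcal B$. By \eqref{muskat-stability}, they agree beyond $t_0$.
\end{proof}

\subsection{Proof of the main theorems}
Fix $\kappa\in(0,1]$, and write $c^{\kappa,\delta}$ for the solution of Lemma~\ref{lemma:smooth}. Replace $T$ by $T/2$, so that $c^{\kappa,\delta}(\delta+\cdot)$ is defined on $[0,T]$ for $\delta<T$.

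\noindent\textbf{Existence and uniqueness:}
By Proposition~\ref{prop:energy}, the functions $c^{\kappa,\delta}(\delta+\cdot)$ are weak solutions that satisfy the hypothesis of Lemma~\ref{lemma:stability} with a common constant $C_*$. Their initial values \eqref{data-delta} converge to $c_0$, with differences tending to zero in $L^2$. Hence, after subtracting $\Hs(y)$, they are Cauchy in $C([0,T];L^2)$ as $\delta\to0$, and their gradients are Cauchy in $L^2((0,T)\times\D)$. The velocities converge by \eqref{darcy-L2}. The limit $c^\kappa$ is a weak solution of \eqref{system}--\eqref{data}, and it inherits \eqref{main-bound}. Lemma~\ref{lemma:stability} then shows that it is the only weak solution.

\noindent\textbf{The profile:}
Fix $t>0$, and let $z=(y-h^{\kappa,\delta})/\ep$ and $\xi=(y-h)/\ep$. By \eqref{interface-rate}, $|z-\xi|\le C(\sqrt t+\delta/\ep)$. This is bounded when $\delta\le\ep$. By \eqref{hardy} and \eqref{uniform},
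\[
\big|c^{\kappa,\delta}-\Phi(z/m_0)\big|\le C\|\Theta\|_re^{-az^2}\le C\sqrt t\,e^{-a\xi^2/2}.
\]
The mean value theorem gives $|\Phi(z/m_0)-\Phi(\xi/m_0)|\le C|z-\xi|e^{-a\xi^2/2}$. Since $c^{\kappa,\delta}(t)-c^\kappa(t)\to0$ in $L^2$, letting $\delta\to0$ proves \eqref{main-profile}.

\noindent\textbf{The rates:}
It follows from \eqref{main-profile} that $|c^\kappa-c|\le Ce^{-a\xi^2/2}$. This gives the upper bound in $L^q$. The bound for $u^\kappa-u$ follows from \eqref{darcy-L2} and \eqref{main-bound}. For the lower bound, fix $x$. The value $c^\kappa(t,x,h(t,x))$ is at distance at least $\frac12$ from one of the numbers $0$ and $1$. Since $|\partial_yc^\kappa|\le C/\ep$, we have $|c^\kappa-c|\ge\frac14$ on an interval of length $\ep/(4C)$ on the corresponding side of the interface. Integration in $x$ completes the proof of Theorem~\ref{theorem:selection}.

Theorem~\ref{theorem:perturbed} follows from Lemma~\ref{lemma:stability}, applied to $c^\kappa$ and $\tilde c$, and from the case $q=2$ of Theorem~\ref{theorem:selection}(3). \qed

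\begin{remark}\label{remark:sharp}
Take $\mu=1$, $\rho(c)=c$, $V=0$ and $h_0=0$, so that $c^\kappa=\Phi(y/\sqrt{\kappa t})$. For a perturbation $\theta(t,y)\cos kx_1$ with $k\geq1$, the linearized equation is
\[
\partial_t\theta=\kappa(\partial_y^2-k^2)\theta+\tfrac k2\,\partial_yc^\kappa\,\big(e^{-k|\cdot|}*\theta\big).
\]
It preserves positivity. The function $\psi=\operatorname{sech}(ky)$ satisfies $\psi''\ge-k^2\psi$ and $e^{-k|y-\tilde y|}\ge\frac14\psi(y)\psi(\tilde y)$. Let $\theta(0)=\psi$ and $J=\int\theta\psi\,dy$. Then
\[
J'\ge\Big(-2\kappa k^2+\frac k8\int\psi^2\,\partial_yc^\kappa\,dy\Big)J .
\]
Given $t_1\le1$, choose $k=\lfloor(\kappa t_1)^{-1/2}\rfloor$. The last integral is then bounded below by a positive absolute constant on $(0,t_1]$. Hence $\|\theta(t_1)\|_{L^2}\ge e^{\sqrt{t_1/\kappa}/C-2}\|\theta(0)\|_{L^2}$.
\end{remark}

\section{Concluding remarks}\label{section:conclusion}
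For analytic periodic graphs, vanishing diffusion selects the classical Muskat interface for a positive time, whatever the sign of the Rayleigh--Taylor function. The instability only uses up analyticity at a finite rate, and the transition layer keeps its diffusive thickness. Three questions are not answered here. The time $T$ may be shorter than the lifespan of the analytic Muskat solution, and we do not know whether convergence persists beyond it. We have not treated interfaces that are not graphs. Finally, the limit is unknown for non-analytic unstable interfaces, and for perturbations that are larger than those allowed by Theorem~\ref{theorem:perturbed}. Mixing solutions may well arise in those cases.

\appendix
\section{Estimates of nonlinear terms}

The following estimates are uniform in $\tau\in[0,\tau_0]$ and $K\in[1,\infty]$. We use that $\la j+l\ra\le\la j\ra\la l\ra$ and $|j+l|_K\le|j|_K+|l|_K$.

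\begin{lemma}\label{lemma:commutator}
Let $r-1\le s\le r+\frac12$. Let $m$ be $M_s$, or $W_{s,\eta_0}$ at a fixed $\eta$. Then
\[
\|m(\varphi f)-\varphi\,mf\|_{L^2}\le\omega(\varphi)\|mf\|_{L^2},\qquad\omega(\varphi)=\sum_j|\hat\varphi(j)|\big(\la j\ra^{r+2}e^{\tau_0|j|}-1\big).
\]
Moreover, $\omega(\varphi)\to0$ as $R\to\infty$ and $\tau_0\to0$, uniformly for $\varphi$ in a bounded set of holomorphic functions on the strip of width $\tau_*$.
\end{lemma}
\begin{proof}
Let $X_j=\la j\ra^{r+2}e^{\tau_0|j|}$. Each of the weights satisfies $X_{k-l}^{-1}\le m(k)/m(l)\le X_{k-l}$. Hence $|m(k)-m(l)|\le(X_{k-l}-1)m(l)$, and Young's convolution inequality gives the bound. The last statement follows from $|\hat\varphi(j)|\le Ce^{-\tau_*|j|}$ and dominated convergence.
\end{proof}

\begin{lemma}\label{lemma:product}
Let $r-1\le s\le r+\frac12$. Then
\begin{equation}\label{tame}
|fg|_s\le C\big(|f|_s|g|_{r-1}+|f|_{r-1}|g|_s\big),
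\end{equation}
and the same inequality holds for $\tn\cdot_s$. If $\Psi$ is a coefficient function and $N_{r-1}$ is small enough, then
\[
\tn{\Psi(c^b,p_0)}_s\le C,\qquad\tn{\Psi(c,p)-\Psi(c^b,p_0)}_s\le CN_s .
\]
\end{lemma}
\begin{proof}
For $A\geq0$, the functions $\ell\mapsto\ell^s$ and $\ell\mapsto\ell^{s+1/2}/(1+A\ell)$ are increasing. They grow by at most a factor $2^{s+1/2}$ when $\ell$ is doubled. Since $\la j+l\ra\le2\max(\la j\ra,\la l\ra)$, both $m=M_s$ and $m=W_{s,\eta_0}(\cdot,\eta)$ satisfy
\[
m(j+l)\le C\big(m(j)e^{\tau|l|_K}+m(l)e^{\tau|j|_K}\big).
\]
Also $\sum_le^{\tau|l|_K}|\hat g(l)|\le C|g|_{r-1}$, because $r-1>(d-1)/2$. Young's inequality gives \eqref{tame}. Applying it at each $\eta$ and integrating gives
\[
[fg]_s\le C\big([f]_s\sup_\eta|g|_{r-1}+[g]_s\sup_\eta|f|_{r-1}\big),
\]
which proves the inequality for $\tn\cdot_s$.

By the Cauchy estimates, the Taylor coefficients $\Psi_\alpha=\partial^\alpha\Psi(c^b,p_0)/\alpha!$ are holomorphic on the strip of width $\tau_*>\tau_0$ and are bounded there by $C^{1+|\alpha|}$, uniformly in $\eta$. Hence $\tn{\Psi_\alpha}_s\le C^{1+|\alpha|}$ by \eqref{embed}. For $\phi=(c-c^b,p-p_0)$ and $|\alpha|\ge1$, the product estimate gives $\tn{\Psi_\alpha\phi^\alpha}_s\le C^{1+|\alpha|}N_{r-1}^{|\alpha|-1}N_s$. Summing the Taylor series completes the proof.
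\end{proof}

\begin{lemma}\label{lemma:hardy}
Inequality \eqref{hardy} holds.
\end{lemma}
\begin{proof}
Integrating $\partial_z(z|f|_s^2e^{2az^2})$ over $\R$ gives
\[
\|f\|_s^2+4a\|zf\|_s^2=-2(zf,\partial_zf)_s\le2a\|zf\|_s^2+\frac1{2a}\|\partial_zf\|_s^2 .
\]
This bounds the first term in \eqref{hardy}. For the second, integrate $\partial_zf$ from the nearer infinity:
\[
|f(z)|_s\le\|\partial_zf\|_s\Big(\int_{|z|}^\infty e^{-2a\tilde z^2}\,d\tilde z\Big)^{1/2}\le Ce^{-az^2}\|\partial_zf\|_s .\qedhere
\]
\end{proof}

\end{document}
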